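# Strict Convexity of the Limit Shape of FPP in Every Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that first-passage percolation on $\mathbb Z^d$, $d\ge2$, has a strictly convex limit shape whenever the passage times have a log-concave density. This includes the exponential law (the Richardson–Eden model) and the uniform law. It follows that geodesics are asymptotically straight in all directions.

## 1. Introduction and main results

This paper concerns the limit shape of first-passage percolation (FPP) on $\mathbb Z^d$. The shape is convex, and it has long been conjectured to be strictly convex when the passage times are continuously distributed; see [2]. We prove this in every dimension for log-concave laws. One step resembles an approximation scheme that de Lima and Valesin [10] used on random geometric graphs.

The shape theorem is due to Richardson [21] and to Cox and Durrett [9]. Durrett and Liggett [11] found flat edges for laws with a large atom, and Häggström and Meester [13] showed that polytopes occur for stationary weights. Strict convexity was recently proved by OpenAI [19] for exponential weights in the plane, together with differentiability. Janjigian, Rassoul-Agha and Seppäläinen [15] adapted the differentiability argument to planar last-passage percolation. To our knowledge, strict convexity was not known for any i.i.d. law when $d\ge3$. We do not use the planar results.

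Give the edges of $\mathbb Z^d$ i.i.d. passage times $\tau_e\ge0$. Let $\tau(\pi)$ be the total time of a path $\pi$, and let $T(u,v)$ be its minimum over paths from $u$ to $v$. We assume:

**(A)** $\tau_e$ has a density $e^{-V}$, where $V:\mathbb R\to(-\infty,\infty]$ is convex.

Such a density is bounded and has an exponential moment. We normalize it so that $\mathbb E\tau_e=1$. The limit $\mu(x)=\lim_n T(0,nx)/n$ extends to a norm on $\mathbb R^d$, and the limit shape is $\mathcal B=\{\mu\le1\}$.

**Theorem 1.1 (Strict convexity).** *Let $d\ge2$ and assume (A). Then the boundary of $\mathcal B$ contains no line segment.*

The theorem follows from two incompatible estimates. Call $p\in\mathbb R^d$ *flat* if $p\cdot x\le\mu(x)$ for all $x$ and the face $F=\{\theta:\mu(\theta)=p\cdot\theta=1\}$ has more than one point. A path $\pi$ from $u$ to $v$ has *gain* $G(\pi)=p\cdot(v-u)-\tau(\pi)$ and *loss* $-G(\pi)$. Write $G(u,v)=p\cdot(v-u)-T(u,v)$ and
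$$G(x)=G(0,x),\qquad \lambda(x)=-\mathbb EG(x),\qquad J(x)=\mu(x)-p\cdot x .$$
Both $\lambda$ and $J$ are subadditive, and $\lambda\ge J\ge0$. Let $\sigma(n)$ be the least $t\ge1$ such that
$$\mathbb P(G(x)>ht)\le e^{-h}\quad\text{for all }|x|\le n\text{ and }h\ge1 .$$
Let $N(n)$ be the least $t\ge\max\{\sigma(n),4d\}$ such that $\lambda(x)\le4t$ whenever $|x|\le n$ and $J(x)\le t$. Thus $N$ measures both the random and the nonrandom fluctuations near the face.

**Theorem 1.2 (Upper bound on a flat face).** *If $p$ is flat, then $N(n)=n^{o(1)}$.*

**Theorem 1.3 (Lower bound on a flat face).** *If $p$ is flat, then $\limsup_n\log N(n)/\log n>0$.*

The scheme of [10], which builds on Garet and Marchand [12], adds a coarse lattice of extra vertices to the graph. These are joined to the true vertices by extra edges too expensive to create shortcuts. Our proof of Theorem 1.2 has a similar construction, with directed extra edges and a lattice fitted to the geometry of $\mathcal B$ near $F$. A flat face lets a path choose cheaply among many independent thin corridors. This rules out large gains between extra vertices, and the extra edges carry that information to all paths.

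That proof also uses Alexander's convex hull argument [1] and a variant of Chen's Gaussian convexity [8]. The use of record scales and chaining to avoid logarithms follows Basu, Sidoravicius and Sly [3]. Theorem 1.3 combines the choice of a scale with bounded entropy increment, in the spirit of [4], with opposite shifts of the weights, in the spirit of Mermin–Wagner arguments [20]. For earlier lower bounds on planar fluctuations, see [18].

The proof gives no bound on the curvature, and it does not cover all continuous laws. It does have the following consequence.

**Corollary 1.4 (Straightness of geodesics).** *Under (A), almost surely, the geodesic from $0$ to $x$ lies within distance $o(|x|)$ of the segment $[0,x]$ as $|x|\to\infty$.*

### 1.1. Notation

We write $|\cdot|$ for the $\ell^1$ norm, so $|p\cdot x|\le|x|$ and every edge has gain at most $1$. Paths are self-avoiding. When $p$ is flat, we fix an extreme point $\theta$ of $F$, which is also extreme in $\mathcal B$, and a second point $\theta'\in F$. Positive constants $C,c$ may change between occurrences. The symbol $O(1)$ may stand for a vector.

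### 1.2. Organization of the paper

Section 2 collects basic estimates, one of which is proved in Appendix A. Section 3 constructs the extra edges, and Section 4 uses them to prove Theorem 1.2. Section 5 proves Theorem 1.3 and does not depend on Sections 3 and 4. Section 6 concludes.

## 2. Basic results on passage times

**Proposition 2.1 (Kesten [16], Alexander [1]).** *For $|x|\ge2$ and $0\le h\le c|x|$,*
$$0\le\mathbb ET(0,x)-\mu(x)\le C|x|^{1/2}\log|x|,\qquad \mathbb P\big(|T(0,x)-\mathbb ET(0,x)|\ge h|x|^{1/2}\big)\le Ce^{-ch}.$$

In particular $N(n)\le n^{3/5}$ for large $n$. Splitting $x$ into about $2J(x)/N(|x|)$ nearly equal lattice vectors gives
$$\lambda(x)\le8J(x)+4N(|x|).\tag{2.1}$$
Since the density is bounded, a union bound over paths gives
$$\mathbb P(\text{some path from }0\text{ has at least }k\text{ edges and time at most }ck)\le e^{-k}.\tag{2.2}$$

We use two further standard facts.

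- **The BK inequality [5].** The probability that several decreasing events are witnessed by edge-disjoint paths is at most the product of their probabilities.
- **The lattice animal bound [17].** Mark edges independently with probability $q$. The largest number of marked edges on a path from $0$ with at most $k$ edges has mean at most $Cq^{1/d}k$.

**Lemma 2.2.** *Almost surely the following holds. If $x_n/n$ converges to a multiple $x$ of an extreme point of $\mathcal B$, then the geodesic from $0$ to $x_n$ lies within $o(n)$ of $[0,x_n]$.*

*Proof.* By Proposition 2.1, (2.2) and Borel–Cantelli, the geodesics have $O(n)$ edges, and $T(u,v)=\mu(v-u)+o(n)$ uniformly for $|u|,|v|=O(n)$. So any limit $z$ of rescaled sites of the geodesics satisfies $\mu(z)+\mu(x-z)=\mu(x)$. Extremality gives $z\in[0,x]$. ∎

The next lemma is proved in Appendix A.

**Lemma 2.3.** *(i) For all $x$ and $h\ge1$,*
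$$\mathbb P\big(|G(x)+\lambda(x)|>\lambda(x)/4+C\sigma(|x|)h\big)\le2e^{-h}.$$
*(ii) For all $c_1>0$ and $A\ge1$ there is $c_2>0$ with the following property. For any $x$, $s$ and $h>0$, if $\mathbb P(G(x)\le s)\ge c_1$ and $\mathbb P(G(x)\ge s+h)\ge c_1$, then $\mathbb P(G(x)\ge s+Ah-1/c_2)\ge c_2$.*

## 3. Approximation scheme for passage times

In Sections 3 and 4 we suppose that $p$ is flat and that $N(n)/n^\alpha$ is unbounded for some $\alpha\in(0,1/2)$. Then infinitely many $n$ satisfy
$$N(k)\le N(n)\max\{(k/n)^\alpha,(k/n)^{4/5}\}\quad\text{for all }k\ge1.\tag{3.1}$$
To see this, let $k_0$ be a record of $N(k)/k^\alpha$ and let $n$ maximize $N(k)/k^{4/5}$ over $k\ge k_0$. We take limits along these $n$ and write $N=N(n)$.

A *cell with parameters $(k,t)$* is a compact convex set $S\subset\{z:|z|\le k,\ J(z)\le t\}$, where $k\le Cn$. We require $S$ to contain a ball about $0$ whose radius tends to infinity with $n$. Let $\|\cdot\|_S$ be the norm with unit ball $S-S$. For fixed $\eta\in(0,1/2]$ put
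$$t_\eta=\eta t+(\eta k/n)^\alpha N .$$

We attach to each site $z$ two *extra vertices* $z^-,z^+$ and directed *extra edges* $z^-\to z\to z^+$. The next lemma says that these edges are unlikely to be shortcuts if their loss is a large multiple of $t_\eta$.

**Lemma 3.1.** *There are deterministic maps $z\mapsto z^\pm\in\mathbb Z^d$ such that $z-z^-$ and $z^+-z$ lie in $\eta S+O(1)$. Every translate $Q$ of $\eta(S-S)$ contains at most $C$ extra vertices, and for $h\ge1$,*
$$\mathbb P\Big(\min_{z\in Q}\min\{G(z^-,z),G(z,z^+)\}<-Ct_\eta h\Big)\le e^{-h}.$$

*Proof.* By John's theorem, $\eta S$ contains a parallelepiped $P$ with $\eta(S-S)\subset C(P-P)$. Let $\mathbb L$ be the lattice whose translates of $P$ tile space, and let $I=\lfloor\log_2(\eta k)\rfloor$. Start from $g_{I+1}=z$ and choose successively $g_i\in2^{-i}\mathbb L$ with $g_{i+1}-g_i\in2^{-i}\eta S$, for $i=I,\dots,1$. Then $z-g_1\in\eta S$ by convexity. Round these points to $\mathbb Z^d$, and let $z^-$ be the rounded $g_1$.

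As $z$ ranges over $Q$, the pair $(g_i,g_{i+1})$ takes at most $C4^{di}$ values. By (2.1) and (3.1), the values of $\lambda$ and $\sigma$ for each such step are at most $C2^{-\alpha i}t_\eta$. By Lemma 2.3(i), all steps at level $i$ have loss at most $C2^{-\alpha i}t_\eta(h+i)$, except with probability $2^{-i-1}e^{-h}$. Sum over $i$. The construction of $z^+$ is symmetric. ∎

A *decomposition* of a path is a division into pieces $\pi_1,\dots,\pi_q$, each with displacement in $S-S$. Consecutive pieces are separated by one edge, and a piece may be a single site. If $\pi_i$ runs from $u_i$ to $v_i$, put
$$x_i=v_i^+-u_i^-,\qquad\lambda_i=\lambda(x_i),\qquad Y_i=\big(G(\pi_i)+\lambda_i/2\big)_+ .$$
The whole path $\pi$ then satisfies
$$G(\pi)\le q+\sum_iY_i-\tfrac12\sum_i\lambda_i.\tag{3.2}$$
A piece is *full* if adding the next edge would take its displacement out of $S-S$. For $\eta\le1/8$ and large $n$, a full piece has $\|x_i\|_S\ge1/2$.

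**Proposition 3.2.** *Let $h\ge1$. With probability at least $1-e^{-h}$, every decomposition of every path from $0$ satisfies*
$$\sum_iY_i\le C\big(\sigma(5k)+t_\eta\big)\big(q\log(1/\eta)+h\big).$$

*Proof.* We have $G(u,v)\le G(u^-,v^+)-G(u^-,u)-G(v,v^+)$. Let $t_*=C(\sigma(5k)+t_\eta)$, and fix the two extra vertices of a piece. By Lemmas 2.3(i) and 3.1, the probability that some piece with these extra vertices has $Y\ge jt_*$ is at most $e^{-2j}$, for each integer $j\ge0$.

For given $q$ there are at most $(C/\eta)^{2dq}$ possible sequences of extra vertices. For each sequence, the BK inequality bounds the probability that $\sum_i\lfloor Y_i/t_*\rfloor\ge R$ by $2^qe^{-R}$. Take $R=Cq\log(1/\eta)+h$ and sum over sequences and over $q$. ∎

To count pieces we use an elementary fact. In any norm on $\mathbb R^d$, and for any vectors $x_i$,
$$\sum_i\|x_i\|\le C\max_I\Big\|\sum_{i\in I}x_i\Big\|.\tag{3.3}$$
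It follows by covering the unit sphere with $C$ sets of diameter $1/2$.

For $t\ge2J(x)$, define the *lens*
$$S(x,t)=\{z:J(z)+J(x-z)\le t\}.$$
It is convex and invariant under $z\mapsto x-z$. It contains the ball of radius $t/8$ about $0$ and lies in the ball of radius $C(|x|+t)$.

**Lemma 3.3.** *Let $S=S(x,t)$ and $\varepsilon\le1$. Decompose a path from $0$ to $Lx+O(1)$ using the cell $\varepsilon S$, and put $\kappa=2q\eta\varepsilon$. Then $\sum_ix_i=Lx+v+O(q)$ for some $v\in\kappa S$, and*
$$\sum_i\|x_i\|_S\le C\Big(L+\kappa+\frac{q+\sum_i\lambda_i}{t}\Big).$$

*Proof.* The first claim follows from Lemma 3.1. Let $z$ be the sum of any subset of the $x_i$. Since $\kappa x-v\in\kappa S$,
$$\Delta:=J(z)+J((L+\kappa)x-z)\le\sum_i\lambda_i+\kappa t+Cq .$$
The convex function defining $S$ equals $\Delta/(L+\kappa)$ at $z/(L+\kappa)$, and is at most $t/2$ at $0$. Hence $z/(L+\kappa+2\Delta/t)\in S$. Apply (3.3). ∎

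## 4. Upper bound on a flat face

Sites in this section depend on $n$. We begin by choosing the best of many translates.

**Lemma 4.1.** *Let $|x|=O(n)$ and $\mathbb EG(y)_-=o(N)$. Suppose that, with probability tending to one, the geodesic from $0$ to $x$ lies in a deterministic set whose translates by multiples of $y$ are disjoint. Then $(G(x)+\lambda(x)/2)_+/N\to0$ in probability, and $\mathbb EG(x)_+=o(N)$.*

*Proof.* Since $\sigma(|x|)=O(N)$, the second conclusion follows from the first. We may pass to subsequences. If $\lambda(x)/N\to\infty$, apply Lemma 2.3(i). Otherwise we may assume that $G(x)/N$ is uniformly integrable and converges in law to some $X$.

For fixed $K$, concatenation gives
$$G(x+Ky)\ge\max_{0\le j\le K}G(jy,x+jy)-\sum_{j<K}\big[G(jy,(j+1)y)_-+G(x+jy,x+(j+1)y)_-\big].$$
The left side has nonpositive mean. Hence $\mathbb E\max_{j\le K}X_j\le0$ for independent copies $X_j$ of $X$. As $K$ is arbitrary, $X\le0$ almost surely. By Lemma 2.3(ii), a limit that is bounded above must be constant. So $X=-\lim\lambda(x)/N$. ∎

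**Lemma 4.2.** *There are sites $y$ with $cn\le|y|\le Cn$ and $\mathbb EG(y)_-=o(N)$.*

*Proof.* Call a sequence $x$ *thin* if $|x|=O(n)$ and $\operatorname{dist}(x,\mathbb R\theta)=o(n)$. By Lemma 2.2, its geodesic stays within some $w=o(n)$ of $\mathbb R\theta$ with probability tending to one. We may take $w\to\infty$. Let $y'$ be a site nearest to $Cw\theta'$. Then $J(y')=O(1)$, so $\mathbb EG(y')_-=o(N)$ by (2.1) and (3.1). For large $C$, the translates of the tube by multiples of $y'$ are disjoint. Thus Lemma 4.1 applies to every thin sequence.

Let $S=S(n\theta,AN)$, with $A$ a large constant. Its points satisfy $\mu(z)+\mu(n\theta-z)\le n+o(n)$, so all sequences in $3(S-S)$ are thin. Fix $L\ge2$. Decompose the geodesic from $0$ to a site nearest to $Ln\theta$ so that all pieces but the last are full. With probability at least $0.9$, this geodesic has loss at most $CL^{4/5}N$.

First take $\eta=1/A$, so that $t_\eta\le CN$. By Proposition 3.2 and (3.2), with probability at least $0.8$,
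$$\sum_i\lambda_i\le CLN+CNq\log A .$$
Lemma 3.3 gives $q\le CL+Cq(\log A)/A$. Fix $A$ so large that this implies $q\le CL$.

Now keep the decomposition and use a much smaller $\eta$. Only $(CL/\eta)^d$ extra vertices can be involved. Apply Lemma 4.1 to their thin differences and Lemma 3.1 to the extra edges. With probability at least $0.9-o(1)$, all the $Y_i$ are at most $Ct_\eta\log(L/\eta)+o(N)$. For small $\eta$ this is below $N/L$, and (3.2) gives $\sum_i\lambda_i\le CL^{4/5}N$.

We have $\sum_ip\cdot x_i\ge Ln/2$, $|x_i|\le Cn$ and $q\le CL$. So at least $cL$ indices have $p\cdot x_i\ge cn$, and one of them has $\lambda_i\le CL^{-1/5}N$. Letting $L\to\infty$ slowly, we obtain a thin sequence $y$ with $cn\le|y|\le Cn$ and $\lambda(y)=o(N)$. Finally, $\mathbb EG(y)_-=\lambda(y)+\mathbb EG(y)_+=o(N)$. ∎

**Lemma 4.3.** *We have $\sigma(n)=o(N)$.*

*Proof.* Apply Lemma 4.1 with a ball of radius $Cn$ and a fixed large multiple of the site from Lemma 4.2. This gives
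$$\max_{|x|\le n}\mathbb EG(x)_+=o(N).\tag{4.1}$$

It remains to control the tail. Fix a small $\varepsilon$, and take $S=\{|z|\le\varepsilon n,\ J(z)\le N\}$ and $\eta=\varepsilon$. Let $|x|\le n$. By (2.2), outside an event of probability $e^{-2n}$, either $G(x)\le0$ or the geodesic has at most $Cn$ edges. In the latter case, decompose it so that all pieces but the last are full.

A subset sum $z$ of the $x_i$ has $|z|\le Cn+3q\varepsilon^2n$ and $J(z)\le\sum_i\lambda_i$. So (3.3) gives
$$q\le C\Big(1/\varepsilon+\sum_i\lambda_i/N\Big).$$
By Proposition 3.2 and (3.2), outside a further event of probability $e^{-2h}$,
$$G(x)\le C\varepsilon^\alpha N\big(q\log(1/\varepsilon)+h\big)-\tfrac12\sum_i\lambda_i\le C\varepsilon^\alpha N(h+\varepsilon^{-2}).$$
Therefore $\mathbb P(G(x)>C\varepsilon^\alpha Nh)\le e^{-h}$ for $\varepsilon^{-2}\le h\le n$. For $h>n$ the event is empty. For $1\le h\le\varepsilon^{-2}$ the same bound follows from (4.1) once $n$ is large. ∎

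*Proof of Theorem 1.2.* We show that for large $n$,
$$\lambda(x)\le2N\quad\text{whenever }|x|\le n\text{ and }J(x)\le N/2 .$$
Together with Lemma 4.3 this gives $N(n)\le N/2$, a contradiction.

Let $S=S(x,N)$ and use the cell $\varepsilon S$. Choose $\varepsilon$ small, and then $\delta$ much smaller than $\varepsilon^2$. By Lemma 4.3 and Proposition 3.2, we can fix $\eta\le\delta$ so that, with probability at least $1/2$, all decompositions satisfy
$$q+\sum_iY_i\le\delta Nq .$$
For a sufficiently large integer $L$, depending on $n$, there is a realization in which this holds and the geodesic from $0$ to $Lx$ has loss at most $L(J(x)+1)$.

Decompose this geodesic by extending each piece as long as its displacement stays in $\varepsilon(S-S)$ and its loss stays at most $\varepsilon N$. By (3.2),
$$\sum_i\lambda_i\le L(N+2)+2\delta Nq .$$
By Lemma 3.3, at most $C(L+\delta q)/\varepsilon$ pieces are full. Every other piece, except the last, has loss exceeding $\varepsilon N$ once its next edge is included. Any piece with its next edge has loss at least $-Y_i-1$. So these other pieces number at most $(L+\delta q)/\varepsilon$. It follows that $q\le CL/\varepsilon$. Since also $\lambda_i\le2\varepsilon N+2Y_i$, we obtain
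$$\frac1L\sum_i\lambda_i\le(1+\varepsilon)N,\qquad\frac1L\sum_i(\lambda_i-2\varepsilon N)_+\le\varepsilon N.\tag{4.2}$$

By Lemma 3.3 and the symmetry of the lens, there are $\kappa'\le\varepsilon$ and $v'\in\kappa'S$ such that
$$(1+\kappa')x=\frac1L\sum_ix_i+v'+O(1/\varepsilon).$$
Apply Carathéodory's theorem for cones to the vectors $(x_i,\lambda_i,(\lambda_i-2\varepsilon N)_+)\in\mathbb R^{d+2}$. Their sum, divided by $L(1+\kappa')$, is a combination with coefficients $s_i\ge0$ of which at most $d+2$ are nonzero.

The site $x'=x-\sum_i\lfloor s_i\rfloor x_i$ has $|x'|\le C\varepsilon n$. By the second bound in (4.2), it also has $J(x')\le C\varepsilon N$. Subadditivity, (2.1) and (3.1) now give
$$\lambda(x)\le\sum_is_i\lambda_i+\lambda(x')\le(1+C\varepsilon^\alpha)N\le2N .\qquad∎$$

## 5. Lower bound on a flat face

Suppose that $p$ is flat and $N(n)=n^{o(1)}$. We find a scale at which avoiding a short stretch of the geodesic costs almost as much as avoiding a long one. At that scale, passage time can be moved freely from one stretch to another. This will contradict an entropy bound.

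### 5.1. Levels, gaps and detours

Let $x$ be a site nearest to $n(\theta+\theta')$, and restrict all paths to $[-n^2,n^2]^d$. A *route* is a path from $0$ to $x$. Let $\gamma$ be the fastest route. The *excess* of a route $\pi$ is $\tau(\pi)-\tau(\gamma)$. The *level* of a site $v$ is $p\cdot v$. The *slab* $I$ consists of the edges whose endpoints both have levels in the interval $I$.

Put $D=N(n^3)\log^3n=n^{o(1)}$. Call the weights *tame* if:

- every path $\pi$ has gain at most $D$ and at most $C(\tau(\pi)+D)$ edges;
- two routes with gain at least $-D$ share no edge in the slab $[n/2,3n/2]$.

Tameness fails with probability $O(e^{-c\log^2n})$. For the first property, use the definition of $\sigma$ and (2.2). For the second, take the broken lines from $0$ to $x$ through $n\theta$ and through $n\theta'$. Follow each with a bounded number of geodesics between points at distance about $cn$, where $c$ is small, and erase loops. Lemma 2.3(i) bounds the losses, and (2.2) keeps the two routes apart in the slab.

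For tame weights, each subpath from $v$ to $v'$ of a route of excess $X$ has passage time in
$$\big[\,p\cdot(v'-v)-D,\ \ p\cdot(v'-v)+X+3D\,\big].\tag{5.1}$$
Hence the level along the route never drops by more than $X+3D$. Also, the route has at most $C(h+X+D)$ edges in any slab of thickness $h$.

Let $b_u$ be the first edge of $\gamma$ that reaches level $u$ or above. Let $\mathcal F_u$ be generated by the weights of edges with an endpoint below level $u$. Then $b_u$ and $\mathcal F_u$ determine $\gamma$ up to $b_u$, and so they determine $b_{u'}$ for all $u'\le u$.

The *slack* of $e\in\gamma$ is the least excess of a route avoiding $e$. Let $\Gamma(u,h)$ be the least total excess of two routes that share no edge in the slab $[u-h,u+h]$. It is nondecreasing in $h$, and for $h\ge1$ it is at least the slack of $b_u$. For tame weights it is at most $4D$ when the slab lies in $[n/2,3n/2]$.

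A *detour* is a path, other than an edge of $\gamma$, that meets $\gamma$ exactly at its two endpoints. Its *span* is the part of $\gamma$ between these endpoints. Its *gap* is its passage time minus that of its span. Every edge of $\gamma$ missed by a route lies in the span of one of that route's detours. The gaps of these detours sum to at most the excess of the route.

Call a number $s$ *$k$-smooth* if $V$ is finite on $[s-kn^{-1/10},s+kn^{-1/10}]$ and $V'$ varies there by at most $n^{-1/40}$. Convexity gives $|V'|\le Cn^{1/40}$ between the quantiles of order $n^{-1/40}$ and $1-n^{-1/40}$. As $V'$ is monotone, $\tau_e$ is $3$-smooth except with probability $Cn^{-1/40}$.

Let $m\in[n^{1/4},n^{1/3}]$ be a power of two, and put $\epsilon=(\log D/\log n)^{1/2}$, which tends to $0$. A level $u$ is *steady* if $b_u$ has slack at least $1/D$ and
$$\Gamma(u,2^km)\le e^{\epsilon k}\,\Gamma(u,2^{-k}m)\quad\text{for }1\le k\le\log_2m .$$
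It is *robust* if:

- for every $h\le m$, the unsteady levels fill less than a tenth of $[u-h,u+h]$;
- every edge of $\gamma$ with level within $D^2$ of $u$ has slack at least $n^{-1/40}$ and a $3$-smooth weight.

### 5.2. Choice of a scale

Fix a power of two $K$. For a level $r$, write $M=Km$ and $\Gamma^+=\Gamma(r,16M)$. The *marked levels* are $r+km$ for $0\le k\le10K$.

From now on, $a$ ranges over the powers of two in $[1/(2D),4D]$. Put $E_a=\{a/2\le\Gamma^+<4a\}$ and
$$W_a=\mathbb P(b_{r+4M}=b,\ E_a\mid\mathcal F_{r+8M})\big|_{b=b_{r+4M}},\qquad W_a'=\mathbb P(b_r=b,\ E_a\mid\mathcal F_{r+M})\big|_{b=b_r}.$$

**Lemma 5.1.** *There is $C_0$, independent of $K$, such that for large $n$ one can choose $m$ and $r\in[0.9n,1.1n]$ with the following properties.*

*(i) The probability that $u$ is not robust is $o(1)$, both for each marked level $u$ and on average over $u\in[r,r+10M]$.*

*(ii) $\sum_a\mathbb E\big[\mathbf 1_{E_a}|\log(W_a/W_a')|\big]\le C_0$.*

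*Proof.* By Markov's inequality, it suffices to prove both statements on average over $r$ and $\log_2m$.

(i) Given the other weights, $e\in\gamma$ exactly when $\tau_e$ is below a threshold, and the slack is the difference. Suppose that lying below the threshold has probability at least $\sqrt s$. Then, given $e\in\gamma$, the slack is at most $s$ with probability at most $C\sqrt s$. Otherwise $e\in\gamma$ forces $\tau_e$ below its $\sqrt s$-quantile. By the lattice animal bound, $\gamma$ has on average at most $Cs^{1/(2d)}n+o(1)$ edges of slack at most $s$. Likewise it has on average at most $Cn^{1-1/(40d)}$ edges whose weight is not $3$-smooth. This handles the requirements on slacks and weights.

Suppose the weights are tame and $b_u$ has slack at least $1/D$. Then $j\mapsto\log\Gamma(u,2^j)$ increases by at most $\log(4D^2)$ while $1\le2^j\le n^{2/3}$. By the Hardy–Littlewood maximal inequality, $u$ is unsteady for at most $C\epsilon^{-1}\log D=o(\log n)$ values of $m$. A second use of that inequality, in the variable $u$, proves (i).

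(ii) Write $M=2^j$ and truncate $\Gamma^+$ to $[1/n,n]$. Let $a_j$ be uniform among the three powers of two for which the truncated value lies in $[a_j/2,4a_j)$. Let $H$ denote Shannon entropy. Chain the conditional probabilities, and use that the negative part of a log-likelihood ratio has mean at most $1$. The sum in (ii) is then at most $3(I_j+I_j'+2)$, where
$$I_j=H(b_r,a_j\mid\mathcal F_{r+M})-H(b_r,a_j\mid\mathcal F_{r+8M}),\qquad I_j'=H(b_{r+4M}\mid b_r,\mathcal F_{r+8M}).$$

Put $h_j=H(b_r,a_j\mid\mathcal F_{r+2^j})$, so that $0\le h_j\le C\log n$. Then
$$I_j\le h_j-h_{j+3}+H(a_{j+3}\mid a_j).$$
The last term is at most $C(1+\mathbb E|\log a_{j+3}-\log a_j|)$. Since $\Gamma$ is monotone, $\sum_jI_j\le C\log n$.

For the other term put $s=r+8M$. Given $\mathcal F_s$, the later crossing edge determines the earlier one, so
$$I_j'=H(b_{s-4M}\mid\mathcal F_s)-H(b_{s-8M}\mid\mathcal F_s).$$
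For fixed $s$, these nonnegative terms sum over $j$ to at most $C\log n$. Average over $s$. Since $j$ takes at least $c\log n$ values, (ii) follows. ∎

Fix such $m$ and $r$. Put $w(\ell)=\min\{1,\max(\ell,\sqrt m)/m\}^{1/4}$.

**Lemma 5.2.** *Let the weights be tame and let $u\in[r,r+10M]$ be robust. Suppose the span of a detour has passage time $\ell$ and contains an edge with level within $D^2$ of $u$. Then the detour has gap at least $0.9\,\Gamma^+w(\ell)$.*

*Proof.* If $\ell\le\sqrt m$, the gap is at least the slack $n^{-1/40}\ge4Dm^{-1/8}$.

Otherwise put $\ell'=\min(\ell,m)$. By (5.1), there is an interval of length $\ell'/2$ in $[u-\ell',u+\ell']$ such that all edges of $\gamma$ in that slab belong to the span. The middle half of this interval contains a steady level $u'$. Comparing $\gamma$ with the route that takes the detour shows that the gap is at least $\Gamma(u',\ell'/8)$. Apply steadiness with the least $k$ such that $2^k\ge\max(32K,8m/\ell')$. This gives
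$$\Gamma(u',\ell'/8)\ge e^{-\epsilon k}\,\Gamma(u',32M)\ge0.9\,w(\ell)\,\Gamma^+ .\qquad∎$$

Let $\delta$ be a small constant, and put $t=t(a)=\delta a^2/m$.

**Lemma 5.3.** *Let $\delta$ be small and $K$ large. Suppose the weights are tame, $\Gamma^+\ge a/4$, and $u\in[r,r+10M]$ is robust. Then $b_u$ is unchanged when $\tau$ is replaced by $\tau+v\ge0$, provided one of the following holds:*

*(a) $v$ is supported in a slab of thickness $3m$, and $\|v\|_2\le\sqrt t$;*

*(b) $\|v\|_1\le a/50$ and $\|v\|_\infty\le a/M$.*

*Proof.* Let $\gamma'$ be a fastest route for $\tau+v$, and let $X$ be its excess for $\tau$. In case (a), $X\le C\sqrt{t(m+X+D)}$. So $X=O(D)$ in both cases.

A detour of $\gamma'$ is at least as fast as its span for $\tau+v$. Its gap is therefore at most the sum of $|v_e|$ over the detour and the span. These have at most $C(\ell+D)$ edges, and at most $Cm$ edges in any slab of thickness $3m$. So the gap is at most $C\sqrt\delta\,aw(\ell)^2$ in case (a). In case (b) it is at most $a\min\{1/50,\ C\max(\ell,\sqrt m)/M\}$.

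Both bounds are below $0.9\,\Gamma^+w(\ell)$. By Lemma 5.2, $\gamma'$ contains every edge of $\gamma$ with level within $D^2$ of $u$. The level along $\gamma'$ never drops by more than $O(D)$, so $\gamma'$ first reaches level $u$ through $b_u$. ∎

### 5.3. Predicting the geodesic

We use large constants $B,L,A$, small constants $\zeta,\delta$, and a large $K$, chosen in this order. The constants $A$ and $B$ are integers.

For each $a$, let $\xi=\tau+\sqrt t\,Z$, where $Z$ has independent standard Gaussian coordinates. Let $\tilde\tau$ be a conditionally independent copy of $\tau$ given $\xi$. Let $\mathbb P_a$ be the law of $(\tau,\xi,\tilde\tau)$. Write $\nu=\sum_a\mathbb P_a$ for the resulting measure on *configurations* $(a,\tau,\xi,\tilde\tau)$.

For $u$ between consecutive marked levels $s$ and $s+m$, let $\Sigma$ be the slab $[s-m,s+2m]$. Take the $\tilde\tau$-fastest path in $\Sigma$ from the lower endpoint of $b_s$ to the upper endpoint of $b_{s+m}$. Let $\tilde b_u$ be its first edge reaching level $u$. With $U_1=[r+2M,r+3M]$ and $U_2=[r+9M,r+10M]$, define
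$$\varphi_i(e)=\frac1M\operatorname{Leb}\{u\in U_i:\tilde b_u=e\}\cdot\mathbf 1\{\tilde\tau_e\text{ is 2-smooth}\}.$$
Then $\|\varphi_i\|_1\le1$ and $\|\varphi_i\|_\infty\le1/M$. These vectors depend only on $\tilde\tau$ and on the edges $b_s$ at the marked levels.

Let $\mathcal R=\{a/2\le\Gamma^+\le6Ba\}$, so that $\nu(\mathcal R)\le\log_2(24B)$. A configuration in $\mathcal R$ is *good* if:

- $\tau$ is tame and $\|\tau-\tilde\tau\|_\infty\le n^{-1/10}$;
- all marked levels are robust;
- in each $U_i$, the robust levels $u$ with $\tilde b_u=b_u$ have measure at least $(1-\zeta)M$.

**Lemma 5.4.** *The configurations in $\mathcal R$ that are not good have $\nu$-measure at most $C_B\delta/\zeta+o(1)$.*

*Proof.* Fix a level $u$ and a slab $\Sigma$ as above. Let $\tau^\Sigma$ equal $\tilde\tau$ on $\Sigma$ and $\tau$ elsewhere. Given $\xi$, the weights are independent with densities proportional to $\exp(-V(s)-(s-\xi_e)^2/2t)$. The Brascamp–Lieb inequality [7] therefore gives, for Lipschitz $f$,
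$$\mathbb E\big(f(\tau)-f(\tau^\Sigma)\big)^2\le2t\,\mathbb E\|\nabla_\Sigma f\|_2^2.\tag{5.2}$$

For an edge $b$, consider the nonnegative weights for which some fastest route first reaches level $u$ through a different edge. Let $\rho_b$ be the Euclidean distance from $\tau$ to this set, varying only the coordinates in $\Sigma$. Let $\chi$ be a Lipschitz cutoff that equals $1$ on $[1/2,6B]$ and vanishes outside $[1/4,7B]$. Apply (5.2) to
$$f_b=\chi(\Gamma^+/a)\min\{1,\rho_b/\sqrt t\}$$
and sum over $b$. At most one $f_b$ is nonzero at any point.

For tame weights, $\|\nabla_\Sigma\Gamma^+\|_2^2\le Cm$, because the three routes defining $\Gamma^+$ have excess $O(D)$. If also $u$ is robust and $\Gamma^+\ge a/4$, then $\rho_{b_u}\ge\sqrt t$ by Lemma 5.3. Weights that are not tame contribute negligibly, since all gradients are polynomially bounded. For given weights, $\chi(\Gamma^+/a)\ne0$ for at most $C_B$ values of $a$. Summing over $a$ yields
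$$\nu\big(\mathcal R,\ b_u(\tau^\Sigma)\ne b_u(\tau)\big)\le C_B\big(\delta+\mathbb P(u\text{ is not robust})\big)+o(1).$$

If $\tau^\Sigma$ is tame and gives the same crossing edges as $\tau$ at levels $s$, $u$ and $s+m$, then $\tilde b_u=b_u$. Integrate over $u$, and use Lemma 5.1(i) and Markov's inequality. The other requirements fail on a part of $\mathcal R$ of measure $o(1)$, by Lemma 5.1(i) and because $t\le n^{-1/4+o(1)}$. ∎

**Lemma 5.5.** *In a good configuration, replace $\tau$ by $\tau-y_1\varphi_1-y_2\varphi_2$, where $|y_i|\le a/100$. Then the edges $b_s$ at the marked levels do not change, and hence neither do the $\varphi_i$. The value $\Gamma^+$ changes by $y_1+y_2+O(\zeta a)$.*

*Proof.* The new weights are positive by $2$-smoothness. The first claim is Lemma 5.3(b).

Consider a route with excess at most $0.8\Gamma^+$, and those of its detours whose span contains $b_u$ for some robust $u\in U_i$. By Lemma 5.2 they satisfy $\sum w(\ell)<1$, so $\sum\max(\ell,\sqrt m)<m$. By (5.1) they account for a set of levels of measure at most $2m$. So the route carries $\varphi_i$-mass at least $1-\zeta-2/K\ge1-2\zeta$.

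The shift changes the time of every route by at most $\Gamma^+/25$. The old and new fastest routes therefore both have original excess below $0.8\Gamma^+$. Hence the minimal passage time changes by $-(y_1+y_2)+O(\zeta a)$.

The old and new optimal pairs in the definition of $\Gamma^+$ have original total excess at most $1.6\Gamma^+$. One route in each pair thus carries $\varphi_i$-mass at least $1-2\zeta$. The two routes together carry at most $1$, since they share no edge in the slab. So the minimal total time of a pair also changes by $-(y_1+y_2)+O(\zeta a)$. Subtract twice the change in the minimal passage time. ∎

### 5.4. Moving passage time along the geodesic

*Proof of Theorem 1.3.* The set $\mathcal C=\{a\le\Gamma^+<2a\}$ has $\nu$-measure $1-o(1)$, since $1/D\le\Gamma^+\le4D$ with probability tending to one. We show that its measure is at most $7/8$.

For a good configuration, put
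$$\kappa_i=-\sum_e\varphi_i(e)\big(V'(\tau_e)+(\tau_e-\xi_e)/t\big).$$
Let $|y_i|\le(A+5B)a$. Subtracting $y_1\varphi_1+y_2\varphi_2$ from $\tau$ multiplies the density of $\mathbb P_a$ by
$$\exp(-\kappa_1y_1-\kappa_2y_2+\mathrm{err}),\qquad|\mathrm{err}|\le\frac{(A+5B)^2}{\delta K}+o(1)\le\frac1{10}.\tag{5.3}$$
The first error term comes from the Gaussian factor. The second comes from $2$-smoothness, since $an^{-1/40}\to0$.

Starting from a good configuration in $\mathcal C$, move $(y_1,y_2)$ from the origin in steps of size $a/100$, as follows.

- **Move $0$:** if $\kappa_1\le1/(10Ba)$, go to $(5Ba,0)$.
- **Move $+$:** if $1/(10Ba)<\kappa_1\le\kappa_2$, go to $(Aa,-Aa)$.
- **Move $-$:** otherwise, go to $(-Aa,Aa)$.

Stop on reaching a configuration that is not good. By Lemma 5.5, for small $\zeta$, the change in $\Gamma^+$ differs from $y_1+y_2$ by less than $a/2$. So we stay in $\mathcal R$.

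For a given move and number of steps, the resulting map is injective, because the $\varphi_i$ can be read from the image. For fixed $(a,\xi,\tilde\tau)$ it is a piecewise translation. By (5.3), it multiplies the density by at least $1/2$. Lemma 5.4 now shows that the starting points that are not good, or are stopped, have measure at most $C(A+B)(C_B\delta/\zeta+o(1))$. This is at most $1/8$ for small $\delta$. Discard these points.

*Move $0$.* The images at $y_1=5ka$, for $1\le k\le B$, are disjoint subsets of $\mathcal R$, because their ranges of $\Gamma^+/a$ are disjoint. So the starting points have measure at most $2\log_2(24B)/B$. This is at most $1/4$ for large $B$.

*Moves $\pm$.* Both endpoints of the move lie in $E_a$. By Lemma 5.1(ii), after discarding starting points of measure at most $5C_0/L\le1/4$, both endpoints satisfy $|\log(W_a/W_a')|\le L$. The move changes neither $b_r$ nor the weights generating $\mathcal F_{r+M}$, so it does not change $W_a'$. Hence it changes $W_a$ by a factor between $e^{-2L}$ and $e^{2L}$.

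Define the *past* of a configuration to consist of $a$, the edge $b_{r+4M}$, and the values of $\tau,\xi,\tilde\tau$ on the edges generating $\mathcal F_{r+8M}$. Under $\sum_a\mathbb P_a(\,\cdot\cap E_a)$, the law of the past has total mass at most $3$. Its density is $W_a$ times the $\mathbb P_a$-density of those values.

Fix one of the two moves. Of its two endpoints, call *fast* the one with the smaller weights on the support of $\varphi_1$, and call the other *slow*. The past determines $\varphi_1$ and contains no weight from the support of $\varphi_2$. So adding $Aa\varphi_1$ is an injective piecewise translation from the pasts of fast endpoints to the pasts of slow endpoints. By (5.3) with $y_2=0$, it multiplies the density of the past by at least $\frac12e^{A/(10B)-2L}$.

The fast endpoints therefore have measure at most $6e^{2L-A/(10B)}$, and the starting points have at most twice that measure. For large $A$, the two moves together contribute at most $1/4$.

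Adding the four contributions gives $\nu(\mathcal C)\le7/8$, a contradiction. ∎

## 6. Strict convexity and straightness of geodesics

*Proof of Theorem 1.1.* Suppose $\partial\mathcal B$ contains a segment. A supporting functional at its midpoint is then flat. Theorems 1.2 and 1.3 show that no flat functional exists. ∎

*Proof of Corollary 1.4.* By Theorem 1.1, every point of $\partial\mathcal B$ is extreme. Every sequence of sites tending to infinity has a subsequence along which $x/|x|$ converges. Lemma 2.2 applies to that subsequence. ∎

## Appendix A. Proof of the convexity bounds

We prove Lemma 2.3 by extrapolating drifts, as Chen [8] does for convex functions of Gaussian vectors. We need the Boué–Dupuis formula [6], in the form proved by Hariya and Watanabe [14]. Let $(B_s)$ be a standard Brownian motion in $\mathbb R^k$, and suppose that $f(B_1)$ and $e^{f(B_1)}$ are integrable. Then
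$$\log\mathbb Ee^{f(B_1)}=\sup_u\big\{\mathbb Ef(B_1+U)-I(u)\big\}.\tag{A.1}$$
Here $U=\int_0^1u_s\,ds$ and $I(u)=\frac12\mathbb E\int_0^1\|u_s\|_2^2\,ds$. The supremum is over progressively measurable $u$ with $I(u)<\infty$.

Write $\tau_e=\psi(g_e)$, with $g_e$ standard Gaussian and $\psi$ increasing. We first check that $\psi''\le C$. Let $\Phi$ be the Gaussian distribution function, and let $Q(s)$ be the density of $\tau_e$ at its $s$-quantile. Then $Q$ is concave, since its derivative is $-V'$ at that quantile. Hence $Q(s)\ge c\min(s,1-s)$ and $-Q'(s)/Q(s)\le1/(1-s)$. As $\psi'=\Phi'/Q(\Phi)$, we get
$$\psi''(g)\le\psi'(g)\Big(\frac{\Phi'(g)}{1-\Phi(g)}-g\Big).$$
For $g\ge0$, the two factors are at most $C(1+g)$ and $C/(1+g)$. For $g\le0$, note that $s/Q(s)$ is nondecreasing and $\int_0^{1/2}ds/Q(s)<\infty$, because $\tau_e\ge0$. So $s/Q(s)\le C/\log(1/s)$ for $s\le1/2$. The two factors are then at most $C/(1+|g|)$ and $1+|g|$.

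*Proof of Lemma 2.3.* It suffices to restrict paths to a large box and then let the box grow. View $G=G(x)$ as a function of $g$. Since $\psi''\le C$, the function $G(g)+C\|g\|_2^2$ is a maximum of convex functions. So for $|A|\ge1$,
$$G(g+AU)\ge G(g)+A\big(G(g+U)-G(g)\big)-CA^2\|U\|_2^2.\tag{A.2}$$

(i) Write $\sigma=\sigma(|x|)$ and $\lambda=\lambda(x)$. Then $\mathbb Ee^{G/2\sigma}\le e$, so (A.1) gives $\mathbb EG(B_1+AU)\le2\sigma+2\sigma A^2I(u)$. Taking $A=\pm4$ in (A.2), we obtain for every $u$
$$\pm\big(\mathbb EG(B_1+U)+\lambda\big)\le(\lambda+2\sigma)/4+C\sigma I(u).$$
Apply (A.1) to $f=\pm(G+\lambda)/(C\sigma)$, with $C$ large enough that $e^f$ is integrable. Markov's inequality gives the claim.

(ii) Apply (A.1) to $-R\,\mathbf 1\{G<s+h\}$ with $R$ large. This gives a drift with $I(u)\le\log(e/c_1)$ and $\mathbb P(G(B_1+U)<s+h)\le c_1/4$. With probability at least $c_1/2$ we then have
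$$G(B_1)\le s,\qquad G(B_1+U)\ge s+h,\qquad\|U\|_2^2\le8I(u)/c_1 .$$
On this event, (A.2) gives $G(B_1+AU)\ge s+Ah-C'$, where $C'$ depends on $c_1$ and $A$ but not on $x,s,h$.

Now apply (A.1) to $R'\,\mathbf 1\{G\ge s+Ah-C'\}$ with the drift $Au$, choosing $R'$ so that $R'c_1/2-A^2\log(e/c_1)\ge1$. It follows that $\mathbb P(G\ge s+Ah-C')\ge e^{-R'}$. ∎
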